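\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\cO{{\mathcal O}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\gr{{\rm gr}}
\def\Proj{{\rm Proj}\,}

\newtheorem{prop}{Proposition}[section]
\newtheorem{dfn}[prop]{Definition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{rem}[prop]{Remark}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{exam}[prop]{Example}

\begin{document}

\title{\sc Einstein-K\"ahler Metrics on Complete Intersections in
Symmetric Toric Fano Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a Fano manifold with $-K_X=rH$ and $Y\subset X$ a smooth complete
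intersection of divisors from $|d_1H|,\ldots,|d_cH|$. We say that $Y$ has
{\em small index} if $r-\sum d_j$ is positive and does not exceed any $d_j$.
We prove that if $X$ is a symmetric toric Fano manifold, then every such $Y$
admits an Einstein-K\"ahler metric. No genericity or symmetry is required of
$Y$, and the case $c=0$ is the theorem of Batyrev and Selivanova. The proof
shows that K-semistability passes from an arbitrary Fano manifold to its smooth
complete intersections of small index. As a special case, all smooth Fano
complete intersections of index $1$ or $2$ in projective space are
Einstein-K\"ahler.
\end{abstract}

\section{Introduction}

A K\"ahler metric on a Fano manifold is called Einstein-K\"ahler if its Ricci
form equals its K\"ahler form. Such a metric exists if and only if the manifold
is K-polystable \cite{CDS,T2,Be}. This condition is usually hard to verify when
the manifold has few automorphisms.

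Let $X$ be a toric Fano $n$-fold with torus $T$, character lattice $M$ and
anticanonical polyhedron $\Delta\subset M_{\R}$. The finite group
$\cW(X)={\mathcal N}(T)/T$, where ${\mathcal N}(T)$ is the normalizer of $T$ in
$Aut(X)$, acts on $M$. One calls $X$ {\bf symmetric} if $M^{\cW(X)}=0$. In 1999,
Batyrev and Selivanova proved that symmetric toric Fano manifolds are
Einstein-K\"ahler \cite{BS}. Wang and Zhu showed that it is enough for the
barycenter of $\Delta$ to be zero \cite{WZ} (see \cite{BB} for the singular
case). This condition is also necessary, and it is strictly weaker than symmetry
\cite{NP}. The method of \cite{BS} was carried over to actions of smaller tori
by S\"u{\ss} \cite{Su} and Cable \cite{Ca}. In all these results a torus acts on
the manifold under consideration. Our purpose is to extend the theorem of
\cite{BS} from $X$ to submanifolds of $X$ on which no torus acts.

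Let $X$ be any Fano $n$-fold and $H$ a line bundle with $-K_X=rH$ for a positive
integer $r$. Let $Y\subset X$ be a smooth complete intersection of $c\geq0$
divisors from $|d_1H|,\ldots,|d_cH|$, of dimension $m=n-c\geq1$. Then
\[ -K_Y=\iota H|_Y,\qquad \iota:=r-d_1-\cdots-d_c. \]
We say that $Y$ has {\bf small index} if $\iota\geq1$ and $\iota\leq d_j$ for
all $j$. For instance, this holds whenever $\iota=1$, and it holds for
hypersurfaces of degree $r/2\leq d<r$.

\medskip
We prove the following.

\begin{theo}\label{main}
Let $X$ be a symmetric toric Fano $n$-fold. Then every smooth complete
intersection $Y\subset X$ of small index admits an Einstein-K\"ahler metric. If
$c\geq1$ and $\dim Y\geq3$, then $Y$ is K-stable.
\end{theo}

For $c=0$ this is the theorem of \cite{BS}, which we use in the proof. The
larger part of the argument does not need $X$ to be toric:

\begin{theo}\label{semi}
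Let $X$ be a K-semistable Fano manifold and $Y\subset X$ a smooth complete
intersection of small index with $\dim Y\geq2$. Then $Y$ is K-semistable. If $X$
is K-stable, then so is $Y$.
\end{theo}

Taking $X=\P^n$ in \ref{main} and discarding linear equations, one gets:

\begin{coro}\label{pn}
A smooth Fano complete intersection in $\P^n$ of multidegree $(d_1,\ldots,d_c)$
is Einstein-K\"ahler if its index $n+1-\sum d_j$ is at most $\min d_j$. In
particular, all smooth complete intersections of index $1$ or $2$ are
Einstein-K\"ahler, in every dimension and codimension.
\end{coro}

Let us compare \ref{pn} with earlier work. A {\em general} Fano complete
intersection in $\P^n$ is K-polystable \cite{CDG}, and the same is conjectured
for all smooth ones (see \cite{CDG,XZ}). Known cases include hypersurfaces of
index $1$ \cite{Fu2}, of index $2$ \cite{AZ1}, and of index $\iota$ and dimension
at least $\iota^3$ \cite{AZ2}. In higher codimension they include intersections
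of two quadrics \cite{AGP} and complete intersections of index $1$ and dimension
at least $10c$ \cite{Zhu}. For recent results on further classes see
\cite{Hu,LiuXu}.

The idea of the proof is to extend a degeneration of $Y$ to a degeneration of
$X$. This is always possible if the equations of $Y$ receive a large weight, and
the limit of $X$ is then a cone. We lower the weight until the Futaki invariants
of the two degenerations become proportional. The obstruction to doing so is a
Kodaira-Spencer class. For small index this class lies in a Hodge cohomology
group, as in Griffiths' theory of residues, and it vanishes because logarithmic
forms can be pulled back. The recognition of a cone by means of a vector field
is borrowed from Wahl \cite{Wa}. Our use of the discriminant follows Mumford's
proof of the GIT stability of smooth hypersurfaces.

It would be desirable to have \ref{main} for all $\iota\geq1$. We do not prove
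this; for $X=\P^n$ it is the conjecture just mentioned. In \ref{semi}, on the
other hand, the restriction on the index cannot be dropped (Example \ref{gr}).

\bigskip
Section 2 collects the facts about valuations and differential forms which we
need. Theorems \ref{main} and \ref{semi} are proved in Section 3. Section 4
contains examples.

\section{Fujita-Li invariant $\beta(v)$}

In this section $Y$ is an arbitrary Fano $m$-fold, $H$ is an ample line bundle
with $-K_Y=\iota H$, and $R=\bigoplus_{k\geq0}R_k$ with $R_k=H^0(Y,kH)$. A
divisorial valuation $v$ is a positive rational multiple of the order of
vanishing along a prime divisor over $Y$. It defines a filtration
$F^\mu R_k=\{g:v(g)\geq\mu\}$. The associated graded ring $R_0=\gr_vR$ is a
domain, bigraded by {\em degree} $k$ and {\em weight} $\mu$. (On a ring, the
subscript $0$ will always refer to the associated graded ring.)

\begin{dfn}
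{\rm Let $A_Y(v)$ be the log discrepancy of $v$. Let $\sigma_Y(v)$ be the limit,
as $k\to\infty$, of the mean weight of $\gr_vR_k$ divided by $k$. The
{\bf Fujita-Li invariant} of $v$ is
\[ \beta_Y(v):=A_Y(v)-\iota\,\sigma_Y(v). \]}
\end{dfn}

Suppose that $v$ is integer-valued and $R_0$ is finitely generated. The Rees
algebra $\cR=\bigoplus_{k,\mu}t^{-\mu}F^\mu R_k$ defines a normal test
configuration $\cY=\Proj\cR\to\C$ with integral central fiber $Y_0=\Proj R_0$.
Its Futaki invariant equals $\beta_Y(v)$ (\cite{Fu1,Li}, see also \cite{BLZ},
\S 2). We call $v$ {\bf special} if, moreover, $\cY$ is $\Q$-Gorenstein and $Y_0$
is a Fano variety with klt singularities. Positive integer multiples of special
valuations are special.

\begin{rem}\label{bhj}
{\rm We use two facts from \cite{BHJ}, \S 4. First, consider a nontrivial
multiplicative filtration of $R$ with rational weights, whose smallest weight is
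$0$ in all large degrees. If its graded ring is a finitely generated domain, then
it comes from a divisorial valuation. Second, let $\eta$ be a rational $m$-form on
$Y$. Viewed as a section of the relative canonical sheaf of $\cY$, it satisfies
\begin{equation}\label{order}
{\rm ord}_{Y_0}(\eta)=A_Y(v)+v({\rm div}\,\eta).
\end{equation}}
\end{rem}

By \cite{LX}, it suffices to test K-stability on special test configurations.
This gives the following form of the criterion of Fujita and Li.

\begin{theo}\label{crit}
{\rm (i)} If $\beta_Y(v)\geq0$ (resp.\ $>0$) for all special $v$, then $Y$ is
K-semistable (resp.\ K-stable).

{\rm (ii)} Let $v$ be a divisorial valuation with $\gr_vR$ finitely generated. If
$Y$ is K-semistable (resp.\ K-stable), then $\beta_Y(v)\geq0$ (resp.\ $>0$). If
$Y$ is K-polystable and $\beta_Y(v)=0$, then a multiple of $v$ is the valuation
defined by a one-parameter subgroup of $Aut(Y)$.
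\end{theo}

\begin{prop}\label{special}
Let $v$ be special and $m\geq2$. Then $R_0=\bigoplus_kH^0(Y_0,kH_0)$ for a Weil
divisor $H_0$ with $\iota H_0\sim-K_{Y_0}$. In particular, $R_0$ is normal.
Moreover,
\[ H^0(Y_0^{\rm reg},\Omega^p(-kH_0))=0\quad
\mbox{for } p\in\{m-1,m\},\ k\geq0. \]
\end{prop}

\noindent{\em Proof.} Since $Y_0$ is an irreducible principal divisor, we have
$\cR=\bigoplus_kH^0(\cY,k\cH)$ for a Weil divisor $\cH$ with
$\iota\cH\sim-K_{\cY}$. The variety $\cY$ is klt. Hence $\cO(k\cH)$ is
Cohen-Macaulay (\cite{KM}, 5.25), and its restriction to $Y_0$ is the reflexive
sheaf $\cO(kH_0)$. The Kawamata-Viehweg theorem gives $H^1(\cY,k\cH)=0$ for
$k\geq0$. This proves the first statement.

The vanishing for $p=m$ is clear. Let $p=m-1\geq1$. The klt Fano variety $Y_0$ is
rationally connected \cite{Zh}, so it has no reflexive $p$-forms (\cite{GKKP},
Theorem 5.1). This is the case $k=0$. For $k>0$ we apply the Bogomolov-Sommese
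theorem (\cite{GKKP}, Theorem 7.2): a $\Q$-Cartier subsheaf of rank one in the
sheaf of reflexive $p$-forms has Iitaka dimension at most $p$. So it cannot be
ample. \hfill$\Box$

\begin{prop}\label{extend}
Let $Z$ be a projective manifold with a smooth divisor $D$. Let $t:\cV\to\C$ be a
smooth morphism of quasi-projective varieties and ${\mathcal D}\subset\cV$ a
divisor smooth over $\C$. Suppose that over $\C^*$ the pair $(\cV,{\mathcal D})$
is identified with $(Z,D)\times\C^*$. Then the pull-back to $Z\times\C^*$ of any
class in $H^q(Z,\Omega_Z^p(\log D))$ extends to a class in
$H^q(\cV,\Omega^p_{\cV/\C}(\log{\mathcal D}))$.
\end{prop}

\noindent{\em Proof.} Put $B={\mathcal D}\cup t^{-1}(0)$. Choose a projective
modification $\pi:\widetilde\cV\to\cV$ which is an isomorphism over $\C^*$, such
that $\widetilde\cV$ is smooth, $\widetilde B=\pi^{-1}(B)$ has simple normal
crossings, and the projection to $Z$ is a morphism on $\widetilde\cV$. The
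preimage of $D$ lies in $\widetilde B$. So our class pulls back to
$H^q(\widetilde\cV,\Omega^p(\log\widetilde B))$. Since $B$ also has simple normal
crossings, one has
$R\pi_*\Omega^p_{\widetilde\cV}(\log\widetilde B)=\Omega^p_{\cV}(\log B)$
(\cite{MP}, Theorem 31.1). It remains to pass to the quotient by $dt/t$, which
maps $\Omega^p_{\cV}(\log B)$ to $\Omega^p_{\cV/\C}(\log{\mathcal D})$.
\hfill$\Box$

\section{Main theorem}

Until the end of the proof of Theorem \ref{semi}, $X$ is an arbitrary Fano
$n$-fold with $-K_X=rH$, and $Y=\{f_1=\cdots=f_c=0\}$ is a smooth complete
intersection with $\deg f_j=d_j$, $c\geq1$, $m\geq2$ and $\iota\geq1$. By
Kodaira vanishing, the ring $S=\bigoplus_kH^0(X,kH)$ is Cohen-Macaulay. Hence
$f_1,\ldots,f_c$ is a regular sequence, $Y$ is connected, and
$R=S/(f_1,\ldots,f_c)$ is the section ring of $Y$. We fix a special valuation $v$
of $Y$ and keep the notation $R_0,\cR,\cY,Y_0$ of Section 2.

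\begin{dfn}
{\rm Let $\tau>0$ be rational. A {\bf $\tau$-lift} of $v$ is a divisorial
valuation $w$ of $X$ such that:

(i) $w(f_j)=d_j\tau$ for all $j$, and $w(g)\leq v(g|_Y)$ for all homogeneous
$g\in S$;

(ii) the initial forms $y_1,\ldots,y_c$ of $f_1,\ldots,f_c$ form a regular
sequence in $S_0=\gr_wS$, and restriction to $Y$ induces an isomorphism
$S_0/(y)\cong R_0$.}
\end{dfn}

In this situation $S_0$ is finitely generated and free over $\C[y]$. It is
normal, because $R_0$ is. Whenever we use Rees algebras, we first multiply $v$,
$w$ and $\tau$ by a common integer to make them integer-valued; this does not
affect the statements below. The Rees algebra $\cS$ of $w$ is then free over
$\C[t,F_1,\ldots,F_c]$, where $F_j=t^{-d_j\tau}f_j$, and $\cS/(F)=\cR$. Both
facts follow from (ii) and the graded Nakayama lemma.

\begin{prop}\label{numbers}
If $w$ is a $\tau$-lift of $v$, then
\[ A_X(w)=A_Y(v)+\tau\sum_jd_j,\qquad
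\sigma_X(w)=\frac{c\,\tau+(m+1)\,\sigma_Y(v)}{n+1}. \]
\end{prop}

\noindent{\em Proof.} Choose homogeneous $g_1,g_2\in S$ with
$\deg g_1=\deg g_2+1$ and $v(g_i|_Y)=0$. Then $w(g_i)=0$. Put $g=g_1/g_2$, and
let $\eta$ be a rational $n$-form on $X$ with divisor $-r\,{\rm div}\,g$. The
residue $\eta_Y$ of $\eta\prod_j(g^{d_j}/f_j)$ along $Y$ has divisor
$-\iota\,{\rm div}(g|_Y)$. At the generic point of $Y_0$, the variety
$\cX=\Proj\cS$ is regular with parameters $t$ and $F_j/g^{d_j}$. By
(\ref{order}), $t^{-A_X(w)}\eta$ generates the relative canonical sheaf of $\cX$
at this point. Taking the residue, we see that
$t^{-A_X(w)+\tau\sum d_j}\eta_Y$ generates the relative canonical sheaf of $\cY$
there. Now (\ref{order}) for $Y$ gives the first formula.

The rings $S_0$ and $R_0[y]$ have the same bigraded Hilbert function. In degree
$k$ the latter is the sum of the spaces $\gr_vR_i\otimes\C[y]_{k-i}$, which have
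mean weight $i\sigma_Y(v)+(k-i)\tau+o(k)$. If they are counted with their
dimensions, the distribution of $x=i/k$ tends to the one with density
proportional to $x^m(1-x)^{c-1}$ on $[0,1]$. Its mean is $(m+1)/(n+1)$, and the
second formula follows. \hfill$\Box$

\begin{prop}\label{curve}
Let $Y$ have small index, and let $w$ be a $\tau$-lift of $v$ with
$\iota\tau>A_Y(v)$. Then for general $a\in\C^c$ there is an isomorphism of
$\C[U]$-algebras
\[ S_0':=S_0[U]/(y_j-a_jU^{d_j})_{j=1,\ldots,c}\ \cong\ R_0[U] \]
which is the identity modulo $U$.
\end{prop}

\noindent{\em Proof.} {\em Step 1. We realize $Y$ as a divisor.} Put
\[ S'=S[u]/(f_j-a_ju^{d_j})_j,\qquad \deg u=1,\qquad X'=\Proj S'. \]
Since $a\neq0$, the projective scheme $X'$ is a complete intersection in the
total space of $H$. It has dimension $m+1$, and $\{u=0\}=Y$. So $X'$ is smooth
along $Y$. The complement $X'\setminus Y$ is a general fiber of the map
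$(f_1,\ldots,f_c)$ from the punctured cone over $X$ to $\C^c$, and is smooth too.
As $S'$ is Cohen-Macaulay, $X'$ is connected and has section ring $S'$. By
adjunction, there is an $(m+1)$-form $\Theta$ on $X'$ with divisor
$-(\iota+1)Y$.

Put $U=t^{-\tau}u$ and $\cS'=\cS[U]/(F_j-a_jU^{d_j})_j$. This algebra is free
over $\C[t,U]$, with $\cS'/(U)=\cR$ and $\cS'/(t)=S_0'$. Thus $S_0'$ is a normal
domain, and $\cS'$ is the Rees algebra of a $\tau$-lift $w'$ of $v$ to $X'$. By
(\ref{order}) and \ref{numbers}, applied to $Y\subset X'$, the order of $\Theta$
along $X_0'=\Proj S_0'$ is
\begin{equation}\label{neg}
A_{X'}(w')-(\iota+1)\tau=A_Y(v)-\iota\tau=:-e<0.
\end{equation}
Since $d_j\geq\iota$ for all $j$, we also have
\begin{equation}\label{thick}
\cS'/(U^\iota)=\cR[U]/(U^\iota).
\end{equation}

Let $\cV$ be the open subset of $\Proj\cS'$ obtained by removing the singular
loci of $X_0'$ and $Y_0$, and let $V_0$ be its central fiber. By \ref{special},
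for each smooth point of $Y_0$ there are elements of $R_0$ of two consecutive
degrees which do not vanish there. Hence $\cO(1)$ is invertible near this point,
$Y_0$ is the Cartier divisor $U=0$ in $X_0'$, and $X_0'$ is smooth there. So
$V_0\cap Y_0=Y_0^{\rm reg}$. We write $\cY$ also for $\cY\cap\cV$. Then $\cV$ and
$\cY$ are smooth over $\C$, and $\cO_{\cV}(1)=\cO_{\cV}(\cY)$.

\medskip
{\em Step 2. The obstruction class.} Let $\cT$ be the sheaf of vector fields on
$\cV$ which are tangent to the fibers of $t$ and to $\cY$, and let
$\cG=\cT(-\iota\cY)$. Differentiation of sections of $\cO(k\cY)$ identifies $\cT$
with the sheaf of $\C[t,U]$-linear derivations of degree $0$ of
$\bigoplus_k\cO_{\cV}(k)$. The punctured cone over $\cV$ is smooth over
${\rm Spec}\,\C[t,U]$, so this description remains valid modulo $U^\iota$.

The Euler derivation of $\cR$ multiplies elements of degree $k$ by $k$. Extend it
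$\C[U]$-linearly to the algebra (\ref{thick}). We obtain a section
$\theta\in H^0(\cV,\cT/\cG)$. Let
\[ \varepsilon\in H^1(\cV,\cG) \]
be its image under the connecting homomorphism. Over $\C^*$ we have
$\cV=X'\times\C^*$, and $\theta$ does not depend on $t$. Hence $\varepsilon$
restricts there to the pull-back of a class
$\varepsilon_1\in H^1(X',\cT_{X'}(-\log Y)(-\iota Y))$.

By (\ref{neg}), $t^e\Theta$ generates $\Omega^{m+1}_{\cV/\C}((\iota+1)\cY)$.
Contraction with this form is an isomorphism
\[ \cG\cong\Omega^m_{\cV/\C}(\log\cY), \]
by which we identify the two sheaves. Over $\C^*$, the class $\varepsilon$ becomes
$t^e$ times the pull-back of the contraction of $\varepsilon_1$ with $\Theta$.
This contraction lies in $H^1(X',\Omega^m_{X'}(\log Y))$. By \ref{extend}, there
is therefore a class $\eta\in H^1(\cV,\cG)$ such that $\varepsilon-t^e\eta$
vanishes over $\C^*$. In other words, $\varepsilon-t^e\eta$ is annihilated by a
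power of $t$.

\medskip
{\em Step 3. There is no torsion.} The kernel of $t$ on $H^1(\cV,\cG)$ is a
quotient of $H^0(V_0,\Omega^m(\log Y_0))$. Suppose that this space contains a
nonzero element. Dividing it by the highest possible power of $U$, we get a
nonzero section of $\Omega^m_{V_0}(\log Y_0)(-kY_0)|_{Y_0^{\rm reg}}$ for some
$k\geq0$. This bundle is an extension of $\Omega^{m-1}_{Y_0^{\rm reg}}(-kH_0)$ by
$\Omega^m_{Y_0^{\rm reg}}(-kH_0)$, so we contradict \ref{special}. Therefore
$\varepsilon=t^e\eta$, and $\varepsilon$ restricts to zero on $V_0$.

\medskip
{\em Step 4. The splitting.} The sheaf $\cT/\cG$ is flat over $\C[t]$. So Step 3
shows that $\theta|_{V_0}$ lifts to a section $\widetilde\theta$ of $\cT|_{V_0}$.
The ring $S_0'$ is normal and $X_0'\setminus V_0$ has codimension at least $2$.
Hence $\widetilde\theta$ is a $\C[U]$-linear derivation of $S_0'$ of degree $0$,
which induces the Euler derivation on $R_0$. On the part of degree $k$ it
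preserves the filtration by powers of $U$, and acts on the $i$-th quotient as
multiplication by $k-i$. These numbers are distinct. So the eigenspace for the
eigenvalue $k$ maps isomorphically onto $\gr_vR_k$. The sum of these eigenspaces
over all $k$ is a subalgebra isomorphic to $R_0$, and it gives
$S_0'\cong R_0[U]$. \hfill$\Box$

\begin{prop}\label{split}
Under the assumptions of \ref{curve}, the projection $S_0\to R_0$ has a section
which is a homomorphism of bigraded algebras.
\end{prop}

\noindent{\em Proof.} Let $J_k\subset S_0$ be the ideal generated by the
monomials in $y$ of degree at least $k$, where $\deg y_j=d_j$. We construct
compatible bigraded sections $\varphi_k:R_0\to S_0/J_k$, starting from
$S_0/J_1=R_0$. Pull back $S_0/J_{k+1}\to S_0/J_k$ along $\varphi_k$. This gives a
square-zero extension of $R_0$ by $R_0\otimes\C[y]_k$. Its class is an element
$o\in{\rm Ex}\otimes\C[y]_k$, where ${\rm Ex}$ is the vector space of square-zero
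extensions of the $\C$-algebra $R_0$ by the module $R_0$.

The value $o(a)\in{\rm Ex}$ is the obstruction to lifting the induced section
$R_0\to S_0'/(U^k)$ to $S_0'/(U^{k+1})$. For general $a$ we have
$S_0'\cong R_0[U]$ by \ref{curve}. The induced section then extends to a
unipotent automorphism of $R_0[U]/(U^k)$. So it has the form
$\exp(UD_1+\cdots+U^{k-1}D_{k-1})$ with derivations $D_i$ of $R_0$, and the same
formula defines a lift. Thus $o(a)=0$ for general $a$, whence $o=0$ and the
extension splits. Because its kernel has square zero, the component of a
splitting which preserves the bidegree is again a splitting. This defines
$\varphi_{k+1}$. Finally, $J_k$ is zero in degrees less than $k$, so the
$\varphi_k$ together define a section $R_0\to S_0$. \hfill$\Box$

\bigskip
We can now lower $\tau$ to the value which is needed.

\begin{theo}\label{lift}
Let $Y$ have small index. Then every special valuation $v$ of $Y$ has a
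$\tau$-lift $w$ with $\tau=A_Y(v)/\iota$. It satisfies $A_X(w)=r\tau$ and
\begin{equation}\label{beta}
\beta_X(w)=\frac{r(m+1)}{\iota(n+1)}\,\beta_Y(v).
\end{equation}
\end{theo}

\noindent{\em Proof.} The two formulas follow from \ref{numbers}, so only the
existence of $w$ needs proof. We use the following remark twice. If the initial
forms of some homogeneous elements generate the graded ring of a valuation, then
every homogeneous element of value $>\mu$ is a polynomial in them whose monomials
all have weight $>\mu$.

Choose a bihomogeneous presentation $R_0=\C[x_1,\ldots,x_s]/(p_1,p_2,\ldots)$
with finitely many relations, and let $\mu_l$ be the weight of $p_l$. Let
$\xi=(\xi_1,\ldots,\xi_s)$ be homogeneous elements of $S$ whose restrictions to
$Y$ have initial forms $x_1,\ldots,x_s$. Then $x\mapsto\xi$, $y\mapsto f$ defines
a surjection $\C[x,y]\to S$. For a given $\tau$, we let $x_i$ have its weight in
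$R_0$ and give $y_j$ the weight $d_j\tau$. Call $\xi$ {\em $\tau$-admissible} if
for every $l$ there is a relation
\[ p_l(\xi)=q_l(\xi,f),\qquad \deg q_l=\deg p_l, \]
where $q_l$ is homogeneous, all its monomials have weight $\geq\mu_l$, and those
not involving $y$ have weight $>\mu_l$. By the remark, applied to
$p_l(\xi)|_Y$, every $\xi$ is $\tau$-admissible for large $\tau$.

{\em A $\tau$-admissible system with $\tau>0$ defines a $\tau$-lift.} Give $S$ the
quotient of the weight filtration of $\C[x,y]$, and let $S_0$ be its graded ring.
By admissibility, the $p_l$ vanish in $S_0/(y)$. Hence $R_0[y]$ surjects onto the
graded ring of the $(y)$-adic filtration of $S_0$. In each degree $k$ both rings
have dimension $\dim S_k$, since $f$ is a regular sequence. So the surjection is
an isomorphism. It follows that $S_0$ is a domain, $y$ is a regular sequence, and
$S_0/(y)=R_0$. By \ref{bhj}, the filtration comes from a divisorial valuation
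$w$, and $w$ is a $\tau$-lift.

Let $D$ be a common multiple of $\iota$ and of all positive integers up to
$\max_l\deg p_l$. Suppose that $\xi$ is $\tau$-admissible, where
$\tau\in\frac1D\Z$ and $\tau>A_Y(v)/\iota$. Let $w$ be the corresponding lift and
$\varphi:R_0\to S_0$ a section given by \ref{split}. Choose $\xi_i'\in S$ with
initial form $\varphi(x_i)$. Then $w(p_l(\xi'))>\mu_l$, and the initial forms of
$\xi'$ and $f$ generate $S_0$. By the remark, $p_l(\xi')=q_l'(\xi',f)$, where
{\em all} monomials of $q_l'$ have weight $>\mu_l$. The excess of such a weight
over $\mu_l$ has the form $b_0+b_1\tau$ with integers $b_0,b_1$ and
$0\leq b_1\leq\deg p_l$. If $b_1>0$, then $-b_0/b_1\in\frac1D\Z$, so the excess
is still nonnegative at $\tau-1/D$. Thus $\xi'$ is $(\tau-1/D)$-admissible.

The number $A_Y(v)$ is a positive integer. Starting from a large $\tau$, we
therefore reach $\tau=A_Y(v)/\iota$ after finitely many steps. \hfill$\Box$

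\bigskip
\noindent{\bf Proof of Theorem \ref{semi}.} We may assume $c\geq1$. Let $v$ be
special and $w$ its lift from \ref{lift}. By \ref{crit}(ii) we have
$\beta_X(w)\geq0$, with strict inequality if $X$ is K-stable. By (\ref{beta}),
the same holds for $\beta_Y(v)$. Now apply \ref{crit}(i). \hfill$\Box$

\bigskip
From now on $X$ is a symmetric toric Fano $n$-fold. Let $e_i$ be the primitive
generators of the rays of its fan, $D_i$ the corresponding divisors, and
$\Delta=\{q:\langle q,e_i\rangle\geq-1\mbox{ for all }i\}$. By symmetry, the
barycenter of $\Delta$ is $0$. The space $H^0(X,kH)$ has a basis of monomials
$\chi_q$, indexed by the points $q$ of $\frac kr\Delta$ in a coset of $M$. Here
$\chi_q$ vanishes along $D_i$ to order $\langle q,e_i\rangle+k/r$. The group
$\cW(X)$ permutes these monomials through its linear action on $q$. Two further
statements are needed to exclude the case $\beta_Y(v)=0$.

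\begin{prop}\label{fields}
Let $Y\subset X$ be a smooth complete intersection of small index with $c\geq1$
and $m\geq3$. Then $Y$ has no nonzero holomorphic vector fields.
\end{prop}

\noindent{\em Proof.} We first show that $H^0(X,\Omega_X^{m-1}(\iota H))=0$.
Otherwise, by the description of toric differential forms (\cite{Dan}, \S 4),
there is a monomial $\chi_q\in H^0(X,\iota H)$ with $q$ in the relative interior
of a face of dimension at least $m-1$. This monomial vanishes on all but at most
$c+1$ of the $D_i$. Hence a sum of at most $c+1$ divisors $D_i$ is linearly
equivalent to $(r-\iota)H$ plus an effective divisor.

Compare $\Delta$ with a pyramid of the same volume over its $i$-th facet. By the
Brunn-Minkowski inequality, the barycenter of the pyramid is at least as far from
this facet as the barycenter of $\Delta$, which lies at lattice distance $1$.
This says that $D_i\cdot H^{n-1}\leq\frac r{n+1}H^n$. Since
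$r-\iota\geq c\,\iota$, we get
\[ \frac{cr}{c+1}\leq r-\iota\leq\frac{(c+1)r}{n+1}. \]
Thus $n+1\leq c+2+1/c$, which contradicts $m\geq3$.

Let $C=\bigoplus_j\cO_Y(-d_jH)$ be the conormal bundle. The tangent bundle
$\Omega_Y^{m-1}(\iota H)$ has a resolution $E_{m-1}\to\cdots\to E_0$ with
\[ E_i={\rm Sym}^iC\otimes\Omega_X^{m-1-i}(\iota H)|_Y. \]
It suffices to show that $H^i(E_i)=0$ for $i\neq1$ and that
$H^1(E_1)\to H^1(E_0)$ is injective. By the Koszul resolution of $\cO_Y$, the
group $H^i(E_i)$ is built from subquotients of sums of the groups
\[ H^{i+k}(X,\Omega_X^{m-1-i}((\iota-d)H)),\qquad 0\leq k\leq c, \]
where $d$ is a sum of $i+k$ of the degrees $d_j$, with repetitions allowed. Note
that $i+k<n$. By Bott vanishing \cite{Dan} and Serre duality,
$H^q(X,\Omega^p_X(lH))=0$ for $0<q<n$ unless $l=0$ and $p=q$. The case $i+k=0$ was
treated above, and $d>\iota$ if $i+k\geq2$. So a nonzero group occurs only for
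$m=3$, $i=1$, $k=0$, $d=\iota$.

For $m=3$, an element of $H^1(E_1)$ is therefore given by classes
$\alpha_j\in H^1(X,\Omega_X^1)$, one for each $j$ with $d_j=\iota$. Its image in
$H^1(E_0)$ is $\sum\alpha_j\wedge df_j$. Up to a nonzero factor, the connecting
homomorphism sends this class to the image of $(\alpha_j\cup c_1(H))_j$ under
\[ \bigoplus_jH^2(X,\Omega_X^2((\iota-d_j)H))
\stackrel{(f_j)}{\longrightarrow}
H^2(X,{\mathcal I}_Y\otimes\Omega_X^2(\iota H)). \]
This map is injective, again by the Koszul resolution and Bott vanishing. Since
$n\geq4$, cup product with $c_1(H)$ is injective on $H^1(X,\Omega^1_X)$ by the
hard Lefschetz theorem. Hence $H^1(E_1)\to H^1(E_0)$ is injective. \hfill$\Box$

\begin{prop}\label{disc}
Let $Y=\{f_1=\cdots=f_c=0\}$ be as in \ref{fields}, and let $\lambda$ be a
one-parameter subgroup of $T$. Suppose that $\langle q,\lambda\rangle\geq0$ for
every monomial $\chi_q$ occurring in any $f_j$. Let $y_j$ be the sum of the terms
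of $f_j$ with $\langle q,\lambda\rangle=0$. Then $\{y_1=\cdots=y_c=0\}$ is a
smooth complete intersection.
\end{prop}

\noindent{\em Proof.} Let $\Sigma\subset\bigoplus_jH^0(X,d_jH)$ be the set of
tuples $(g_1,\ldots,g_c)$ having a common zero at which $dg_1,\ldots,dg_c$ are
linearly dependent. It is a proper closed subset. The ample bundle $H$ on the
smooth toric variety $X$ is very ample, so $1$-jets at a point can be prescribed
arbitrarily. Hence $\Sigma$ is irreducible.

We claim that $\Sigma$ is a hypersurface. For general $g_1,\ldots,g_{c-1}$, let
$Z$ be their common zero locus, a manifold of dimension $m+1$ embedded by
$|d_cH|$. The fiber of $\Sigma$ over $(g_1,\ldots,g_{c-1})$ is the cone over the
dual variety of $Z$. Suppose that it is not a hypersurface. Then either $Z$ is a
linear space, or it has dual defect $\delta>0$ and contains a line $\ell$ with
$-K_Z\cdot\ell=(\dim Z+\delta+2)/2$ (\cite{Ein}, \S 2). In both cases there is a
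line with $-K_Z\cdot\ell>2$. But $-K_Z\cdot\ell=(\iota+d_c)/d_c\leq2$, and the
claim follows.

Let $\Phi$ be an irreducible equation of $\Sigma$, written as a polynomial in the
coefficients $z_{j,q}$ of the $g_j$. The set $\Sigma$ is preserved by $T$ and by
rescaling each $g_j$. So the vector $\sum n_{j,q}\,q\in M_{\Q}$ is the same for
all monomials $\prod z_{j,q}^{n_{j,q}}$ of $\Phi$. Since $\cW(X)$ preserves
$\Sigma$, this vector is $\cW(X)$-invariant. It is therefore zero, because $X$ is
symmetric. Consequently, a monomial of $\Phi$ which does not vanish at $f$
involves only indices $q$ with $\langle q,\lambda\rangle=0$. Thus
$\Phi(y)=\Phi(f)\neq0$. \hfill$\Box$

\bigskip
\noindent{\bf Proof of Theorem \ref{main}.} By \cite{BS}, $X$ is
Einstein-K\"ahler, and hence K-polystable \cite{Be}. So we may assume $c\geq1$.
If $m=1$, then $Y=\P^1$. If $m=2$, then $Y$ is a del Pezzo surface whose Futaki
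character vanishes by \ref{semi}, and it is Einstein-K\"ahler by \cite{T1}.

Let $m\geq3$. We know that $\beta_Y(v)\geq0$ for all special $v$. Suppose that
$\beta_Y(v)=0$ for one of them, and let $w$ be its lift from \ref{lift}. Then
$\beta_X(w)=0$. By \ref{crit}(ii), after rescaling $v$ and applying an
automorphism of $X$, we may assume that $w$ is the toric valuation of a
one-parameter subgroup $\lambda$ of $T$. For $\chi_q\in H^0(X,kH)$ we then have
\[ w(\chi_q)=\langle q,\lambda\rangle+\frac krA_X(w)
=\langle q,\lambda\rangle+k\tau. \]
Since $w(f_j)=d_j\tau$, the hypothesis of \ref{disc} holds. Under the natural
identification $\gr_wS=S$, the sections $y_j$ of \ref{disc} are the initial forms
of the $f_j$. Hence $Y_0=\Proj S/(y)$ is a smooth complete intersection of small
index. The group $\lambda$ acts nontrivially on $Y_0$, because $v$ is not constant
on $R_k\setminus\{0\}$ for large $k$. This contradicts \ref{fields}.

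Thus $\beta_Y(v)>0$ for all special $v$, and $Y$ is K-stable. By \cite{CDS,T2},
it admits an Einstein-K\"ahler metric. \hfill$\Box$

\section{Some examples}

The first three examples illustrate Theorem \ref{main}, and the last two concern
Theorem \ref{semi}.

\begin{exam}
{\rm Let $X=(\P^{r-1})^k$ with $r,k\geq2$, and $H=\cO(1,\ldots,1)$. All smooth
complete intersections of $r-1$ divisors of multidegree $(1,\ldots,1)$ are
Einstein-K\"ahler. So are all smooth hypersurfaces of multidegree $(d,\ldots,d)$
with $r/2\leq d<r$. For $r=2$, $k=3$ we obtain the del Pezzo surface of degree
$6$. It is not K-stable, so the condition $\dim Y\geq3$ in \ref{main} is needed.}
\end{exam}

\begin{exam}
{\rm Let $p>q\geq1$ and $l=p+q-1$. The manifold
$X=\P(\cO(p,q)\oplus\cO(q,p))$ over $\P^l\times\P^l$ is the symmetric toric Fano
manifold $S_{l,p-q}$ of \cite{BS}, Example 4.2. One has $-K_X=2H$, where $H$ is
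the tautological bundle. A section of $H$ is a pair of forms of bidegrees $(p,q)$
and $(q,p)$. If they cut out a smooth complete intersection $Z$, then the
corresponding divisor is the blow-up of $\P^l\times\P^l$ along $Z$. All these
blow-ups are therefore K-stable. For $(p,q)=(2,1)$ they are the blow-ups of
$\P^2\times\P^2$ along K3 surfaces of this type.}
\end{exam}

\begin{exam}
{\rm Let $X$ be any symmetric toric Fano manifold and $r\geq2$. Write $X$ as a
torus quotient of an open subset of an affine space, and repeat each homogeneous
coordinate $r$ times. We obtain a smooth toric variety $X^{(r)}$ with the same
Picard group and ample cone as $X$, whose anticanonical class is $r(-K_X)$. The
permutations of the repeated coordinates, together with $\cW(X)$, show that
$X^{(r)}$ is symmetric. Thus every symmetric toric Fano manifold gives rise to
infinitely many families of Fano manifolds, with the same Picard number, in which
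all smooth members are K-stable.}
\end{exam}

\begin{exam}
{\rm Rational homogeneous manifolds are Einstein-K\"ahler, so \ref{semi} applies
to them. Every prime Fano $3$-fold of genus $7$, $8$, $9$ or $10$ is a linear
section of index $1$ of such a manifold \cite{Mu,BKM}. Hence it is K-semistable.
For genus at most $9$ this also follows from \cite{AZ2}. The case of genus $10$
leaves only genus $12$ in Problem 10 of \cite{XZ}, which asks for the
K-semistability of all smooth Fano $3$-folds of Picard number $1$.}
\end{exam}

\begin{exam}\label{gr}
{\rm A smooth linear section of codimension $2$ of the Grassmannian $Gr(2,5)$ is
not K-semistable \cite{Fu3}. Here $d_1=d_2=1$ and $\iota=3$. So the condition
$\iota\leq\min d_j$ in \ref{semi} cannot be replaced by $\iota\leq3\min d_j$.}
\end{exam}

\end{document}
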